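\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Sym}{\operatorname{Sym}}
\begin{document}

\title{Kodaira-Spencer forms and a polynomial bound in the geometric Mordell conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a nonconstant curve of genus $g\geq 2$ over $\CC(t)$ with $s$ places of bad reduction has at most $Cg^{23}s^{50}$ rational points, where $C$ is an absolute constant. Over any complex function field of one variable, the number of rational points on a nonisotrivial curve of given genus is likewise bounded by a polynomial in $s$. Earlier bounds were exponential in $s$. The proof uses a global Kodaira-Spencer form to put all the rational points on one differential equation of order at most $25$.
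\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Finiteness theorems over function fields are often proved by showing that rational points solve a differential equation. Well known instances are:
\begin{itemize}
\item Manin's proof of the geometric Mordell conjecture by Picard-Fuchs equations \cite{Manin},
\item Grauert's proof, which lifts sections to a projectivized tangent bundle \cite{Grauert},
\item the theorems of Noguchi and Martin-Deschamps on varieties with ample cotangent bundle \cite{Noguchi,MD},
\item the effective Mordell-Lang bounds of Buium, Hrushovski and Pillay, and Binyamini \cite{Buium93,HP,Binyamini}.
\end{itemize}

Much of the later work asks how many points there can be. Throughout, $B$ is a smooth projective complex curve of genus $q$ and $K=\CC(B)$. We let $X/K$ be a smooth projective geometrically connected curve of genus $g\geq2$, with $s$ places of bad reduction. The function field version of the conjecture of Caporaso, Harris and Mazur \cite{CHM} predicts that, for nonisotrivial $X$, the number $|X(K)|$ is bounded in terms of $g$ and $K$.

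Unconditional bounds depend on $s$. Caporaso \cite{Caporaso} proved that there is a bound in terms of $(g,q,s)$, and Heier \cite{Heier} made it effective. The uniform Mordell-Lang theorem \cite{DGH,Kuhne} gives $c(g)^{1+r}$, where $r$ is the rank of the relevant Mordell-Weil group; see \cite{Yu} for explicit constants and \cite{HLY} for semiabelian varieties. Torsion is now bounded uniformly \cite{LY}, but the general bound for $r$ is still linear in $s$. All of these estimates for $|X(K)|$ are therefore at least exponential in $s$, and we know of no earlier subexponential bound, even for $K=\CC(t)$ and $g=2$.

The problem solved here is whether $|X(K)|$ is polynomially bounded in $s$. Put
\[
k(g)=25\quad\text{for }2\leq g\leq 11,\qquad k(g)=5\quad\text{for }g\geq12 .
\]

\begin{theorem}\label{T:main}
There is an absolute constant $C$ such that, if $s>Cg^2\max\{q-1,0\}$, then
\[
|X(K)|\leq C\,g^{23}\,(q+s)^{2k(g)}.
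\]
\end{theorem}

\begin{cor}\label{C:main}
\begin{enumerate}
\item If $K=\CC(t)$ and $X$ is not the base change of a complex curve, then $|X(K)|\leq Cg^{23}s^{50}$.
\item For any $K$ and any nonisotrivial $X$, we have $|X(K)|\leq c(g,q)(s+1)^{50}$, where $c(g,q)$ depends only on $g$ and $q$.
\end{enumerate}
In both statements $50$ can be replaced by $10$ when $g\geq12$.
\end{cor}

Theorem~\ref{T:main} allows isotrivial twists. As a result it also gives a polynomial bound in the theorem of de Franchis when the source curve is hyperelliptic (Corollary~\ref{C:deFranchis}).

We do not prove the conjecture of Caporaso, Harris and Mazur, since our bound still grows with $s$. Also, when $q\geq2$ and $s$ is below the threshold of Theorem~\ref{T:main}, we have only a classical argument, so the constant $c(g,q)$ that we obtain is not polynomial in $q$.

\subsection{Kodaira-Spencer forms, differential equations, and counting}
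Our starting point is the work of Dupuy and Freitag \cite{DF}, which builds on Rosen \cite{Rosen} and Buium \cite{Buium94}. They consider the sheaf $\Omega^\tau_{X/K}$ of Kodaira-Spencer forms (KS-forms), the extension of $\Omega^1_{X/K}$ by $\OO_X$ given by the Kodaira-Spencer class. A global KS-form is an order one differential equation on a nonisotrivial curve, and they prove that such forms exist on certain curves by a dimension count.

Rational points have no reason to solve those equations. To force them to, we allow forms of higher order and carry out the count on the minimal model $S\to B$ of $X$. The resulting form is integral at every place of $K$, and its value at a rational point then vanishes for degree reasons.

\begin{theorem}\label{T:equation}
There are absolute constants $C$ and $m$ such that, if $s>Cg^2\max\{q-1,0\}$, then $X$ carries a nonzero global KS-form of order at most $k(g)$ and weight at most $m$ which vanishes at the prolongation of every point of $X(K)$.
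\end{theorem}

Order and weight are defined in Section~\ref{S:forms}. The count on $S$ is the Riemann-Roch computation of Green and Griffiths \cite{GG}, which extends Bogomolov's in order one \cite{Bog77}. What we add at this step is that Xiao's slope inequality \cite{Xiao} makes the order and the weight independent of $X$.

The bound on the order is the source of the improvement. In \cite{Buium93,HP,Binyamini} the points are cut out by differential equations whose order grows with the rank, and B\'ezout's theorem is applied in a space whose dimension grows with it. Here a rational point is determined by initial conditions on a variety of dimension at most $25$. We show that the initial conditions of rational points are cut out by polynomials of degree $O(g^4(q+s)^2)$. Polynomial counts of algebraic solutions of differential equations also appear, in a different setting, in \cite{BCN}.

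\subsection{The arithmetic analog}
If $X$ is a plane curve of fixed degree over $\CC(t)$ whose coefficients are polynomials of degree at most $h$, then $s=O(h)$. Corollary~\ref{C:main} thus bounds the number of points by a power of the logarithmic height of the equation. Over number fields, a uniform bound follows from the Bombieri-Lang conjecture \cite{CHM}, a proof of which is reported in \cite{Serre} to have been announced. We make no use of that announcement. Our method differentiates along $B$ and says nothing about number fields.

\section{Background on prolongations and fibered surfaces}

\subsection{Prolongations}
Fix a nonconstant $t\in K$ and put $\delta=d/dt$. We write $\tau^kX$ for the $k$th prolongation of $X$ and $\nabla_k\colon X(K)\to\tau^kX(K)$ for the map that takes a point to its first $k$ derivatives \cite[Chapter 3]{Buium94}. Let $\OO_X^{[k]}$ be the direct image on $X$ of the structure sheaf of $\tau^kX$. If $x$ is an \'etale coordinate on an open subset of $X$, then over that subset
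\[
\OO_X^{[k]}=\OO_X[x',x'',\dots,x^{(k)}]
\]
is a polynomial ring. In particular $\tau^kX$ is integral.

\subsection{The minimal model}
Let $f\colon S\to B$ be the relatively minimal model of $X$, so that $s$ is the number of singular fibers. Let $F$ be a fiber. We identify a point $P\in X(K)$ with the corresponding section, and with its image in $S$. Put
\[
K_f=K_S-f^*K_B,\qquad \chi_f=\deg f_*\OO_S(K_f),\qquad e_f=c_2(S)-4(g-1)(q-1).
\]
We use the following published results.

\begin{theorem}\label{T:facts}
\begin{enumerate}
\item \textup{(\cite{Beauville}, \cite[Chapter III]{BHPV})} The divisor $K_f$ is nef, and $K_f^2=0$ only if $f$ is smooth and isotrivial. Moreover $K_f^2+e_f=12\chi_f$ and $e_f\geq s$.
\item \textup{(Xiao \cite{Xiao})} $K_f^2\geq(4-4/g)\chi_f$.
\item \textup{(Tan \cite[Theorem A]{Tan})} If $K_f^2>0$ and $P\in X(K)$, then
\[
K_f\cdot P+K_f^2\leq(2g-1)(2q-2+3s).
\]
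\end{enumerate}
\end{theorem}

The first two parts give
\begin{equation}\label{E:euler}
s\leq e_f\leq\frac{2g+1}{g-1}\,K_f^2\leq 5K_f^2 .
\end{equation}
So $K_f^2>0$ whenever $s\geq1$ or $X$ is nonisotrivial. The next lemma is classical.

\begin{lemma}\label{L:basic}
Suppose that $K_f^2>0$ and that $X(K)$ is nonempty.
\begin{enumerate}
\item Every $P\in X(K)$ satisfies $K_f\cdot P\geq K_f^2/(4g(g-1))$.
\item The set $X(K)$ is finite, of size bounded in terms of $g$, $q$ and $s$.
\item If $q\geq1$, then $S$ is a minimal surface of general type, and for $P\in X(K)$,
\[
c_2(S)\leq\frac{2g+1}{g-1}K_S^2,\qquad K_S^2\leq14g(q+s),\qquad K_S\cdot P\leq7g(q+s).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $h=K_f\cdot P$. Adjunction gives $P^2=-h$. By Theorem~\ref{T:facts}(3), both $h$ and $K_f^2$ are at most $6g(q+s)$. By the Hodge index theorem, a divisor orthogonal to $F$ has nonpositive square. For $K_f-(2g-2)P$ this says $K_f^2\leq4g(g-1)h$, which is (1).

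For (2), let $P'\neq P$ and $h'=K_f\cdot P'$. The same fact, applied to $K_f-(g-1)(P+P')$, gives $2P\cdot P'\leq3(h+h')$. Hence
\[
0<-(P-P')^2\leq4(h+h')\leq48g(q+s).
\]
If $\ell$ is an integer with $\ell^2>48g(q+s)$, it follows that distinct sections have distinct classes in $\operatorname{Num}(S)/\ell\operatorname{Num}(S)$. So $|X(K)|\leq\ell^{b_2(S)}$. Now $b_2(S)=c_2(S)-2+2b_1(S)$ and $b_1(S)\leq2(g+q)$, while $c_2(S)$ is bounded by \eqref{E:euler} and the bound on $K_f^2$.

For (3), $K_S$ is numerically equivalent to $K_f+(2q-2)F$. It is therefore nef, with $K_S^2=K_f^2+8(g-1)(q-1)>0$. The inequalities follow from \eqref{E:euler} and the bounds on $h$ and $K_f^2$.
\end{proof}

\section{Kodaira-Spencer forms of higher order}\label{S:forms}

\subsection{The sheaves of forms}
Give the monomial $(x')^{a_1}\cdots(x^{(k)})^{a_k}$ the \emph{weight} $\sum ia_i$. For a local function $u$ on $X$, induction on $i$ shows that
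\begin{equation}\label{E:chain}
u^{(i)}=\frac{\partial u}{\partial x}\,x^{(i)}+\bigl(\text{a polynomial in }x',\dots,x^{(i-1)}\text{ of weight at most }i\bigr).
\end{equation}
So the following definition does not depend on the coordinate.

\begin{definition}
The sheaf $\Omega^\tau_{k,m}$ of \emph{KS-forms of order at most $k$ and weight at most $m$} is the $\OO_X$-submodule of $\OO_X^{[k]}$ spanned locally by the monomials of weight at most $m$.
\end{definition}

The sheaf $\Omega^\tau_{1,1}$ is the sheaf $\Omega^\tau_{X/K}$ of \cite{DF}. A global section $\eta$ of $\Omega^\tau_{k,m}$ is a function on $\tau^kX$, and $\eta(\nabla_kP)=0$ is a differential equation for $P$. Write $\omega=\Omega^1_{X/K}$.

\begin{lemma}\label{L:filtration}
For $0\leq m'\leq m$, the sheaf $\Omega^\tau_{k,m}/\Omega^\tau_{k,m'}$ has a filtration with one quotient $\omega^{a_1+\dots+a_k}$ for each $(a_1,\dots,a_k)$ with $m'<\sum ia_i\leq m$.
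\end{lemma}

\begin{proof}
Order the monomials first by weight and then lexicographically by $(a_k,\dots,a_1)$. By \eqref{E:chain}, passing from the coordinate $x$ to a coordinate $u$ multiplies a monomial by $(\partial u/\partial x)^{a_1+\dots+a_k}$, modulo earlier monomials.
\end{proof}

\subsection{Forms coming from the total space}
For a smooth complex variety $V$, let $E_{k,m}(V)$ be the Green-Griffiths bundle of jet differentials \cite{GG,Demailly}. Its local sections are the functions on $k$-jets of parametrized curves in $V$ which are polynomial in the derivatives of the coordinates and homogeneous of weight $m$. It has a filtration with quotients
\begin{equation}\label{E:GG}
\Sym^{\ell_1}\Omega^1_V\otimes\dots\otimes\Sym^{\ell_k}\Omega^1_V,\qquad \ell_1+2\ell_2+\dots+k\ell_k=m .
\end{equation}

\begin{lemma}\label{L:restriction}
Suppose that $q\geq1$ and $H^0(S,E_{k,m}(S)\otimes K_S^{-1})\neq0$. Then there is a nonzero $\eta\in H^0(X,\Omega^\tau_{k,m})$ such that $\eta(\nabla_kP)=0$ for every $P\in X(K)$ with $K_S\cdot P>m(2q-2)$.
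\end{lemma}

\begin{proof}
Let $\theta$ be a nonzero section, and let $P$ be as in the statement. Composing jets of curves in $B$ with $P$ gives a section $P^*\theta$ of $E_{k,m}(B)\otimes P^*K_S^{-1}$. By \eqref{E:GG}, this bundle is filtered by line bundles $K_B^\ell\otimes P^*K_S^{-1}$ with $\ell\leq m$. All of them have negative degree, so $P^*\theta=0$.

Work over an open subset of $B$ where $f$ is smooth and $t$ is \'etale. Consider a $k$-jet of a curve $v\mapsto(t(v),x(v))$ in $S$, and write $t_i=d^it/dv^i$. If $t_1\neq0$, the jet is equivalent to the tuple $(t_1,\dots,t_k)$ together with a $k$-jet of a local section of $f$. The latter has coordinates $t,x,x',\dots,x^{(k)}$, where the derivatives are taken with respect to $t$. By the chain rule, $d^ix/dv^i$ is a linear combination of $x',\dots,x^{(i)}$ whose coefficients are polynomials in $t_1,\dots,t_i$. Hence, over the generic point of $B$,
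\[
\theta=\sum_\beta\theta_\beta\,t_1^{\beta_1}\cdots t_k^{\beta_k},
\]
where each $\theta_\beta$ has weight at most $m$ in $x',\dots,x^{(k)}$.

This decomposition of jets does not depend on $x$, and $K_S|_X\cong\omega$. So the $\theta_\beta$ are global sections of $\Omega^\tau_{k,m}\otimes\omega^{-1}$. Jets with $t_1\neq0$ are dense, so some $\theta_\beta$ is nonzero. Since $t_1,\dots,t_k$ are independent variables, $P^*\theta=0$ implies $\theta_\beta(\nabla_kP)=0$ for all $\beta$. Take for $\eta$ the product of a nonzero $\theta_\beta$ with a nonzero section of $\omega$.
\end{proof}

\section{From forms to polynomial ODEs}\label{S:ode}

In this section and the next we assume that $q\geq1$, that $K_f^2>0$, and that $X(K)$ is nonempty.

\subsection{A plane model}
By Bombieri's theorem \cite{Bombieri}, the linear system $|5K_S|$ on a minimal surface of general type has no base points and defines a birational morphism. Choose general $\sigma_0,\sigma_1,\sigma_2\in H^0(S,5K_S)$, and put
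\[
y=\sigma_1/\sigma_0,\qquad z=\sigma_2/\sigma_0 .
\]
The $\sigma_i$ have no common zero, and $y$ is transcendental over $K$. The ratios $\sigma/\sigma_0$ with $\sigma\in H^0(S,5K_S)$ generate $K(X)$, so $K(X)=K(y,z)$ by the primitive element theorem. Thus $f$ and the $\sigma_i$ map $S$ birationally onto a divisor in $B\times\PP^2$. This divisor is defined by a homogeneous form $\Psi^{\mathrm h}$ of degree $d$ with coefficients in $H^0(B,\mathcal N)$, for a line bundle $\mathcal N$ on $B$. Intersecting with the hyperplane class and with a fiber gives
\begin{equation}\label{E:bidegree}
d=5K_S\cdot F=10(g-1),\qquad \deg\mathcal N=25K_S^2\leq350g(q+s).
\end{equation}
Fix a nonzero rational section of $\mathcal N$, and use it to regard $\Psi(Y,Z)=\Psi^{\mathrm h}(1,Y,Z)$ as an element of $K[Y,Z]$. Subscripts denote partial derivatives.

Call $P\in X(K)$ \emph{regular} if $\sigma_0(P)\neq0$ and $\Psi_Z(y(P),z(P))\neq0$. The other points are zeros of $\sigma_0\Psi^{\mathrm h}_Z(\sigma_0,\sigma_1,\sigma_2)$, which is a nonzero section of $\omega^{5d}$. So there are at most $d^2$ of them. The plane curve $\Psi=0$ is smooth where $\Psi_Z\neq0$. Hence $P\mapsto(y(P),z(P))$ is a bijection from the regular points to the solutions in $K^2$ of $\Psi=0$, $\Psi_Z\neq0$.

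\subsection{An equation in one unknown}
\begin{lemma}\label{L:elimination}
Let $\eta\in H^0(X,\Omega^\tau_{k,m})$ be nonzero. There is a nonzero $Q\in K[Y_0,\dots,Y_k]$ of degree at most $D=c_1g$, where $c_1$ depends only on $k$ and $m$, such that
\[
Q\bigl(y(P),\delta y(P),\dots,\delta^ky(P)\bigr)=0
\]
for every regular $P$ with $\eta(\nabla_kP)=0$.
\end{lemma}

\begin{proof}
Put $L=\omega^5$, so that the $\sigma_i$ restrict to sections of $L$. The quotient rule shows that $\sigma_0^{j+1}y^{(j)}$ is a global section of $\Omega^\tau_{k,j}\otimes L^{j+1}$ for $0\leq j\leq k$. Let $D\geq m$, and put
\[
W=H^0\bigl(X,\Omega^\tau_{k,kD}\otimes L^{(k+1)D}\bigr),\qquad W'=H^0\bigl(X,\Omega^\tau_{k,kD-m}\otimes L^{(k+1)D}\bigr).
\]
Then $Q\mapsto\sigma_0^{(k+1)D}Q(y,y',\dots,y^{(k)})$ is a linear map from the polynomials of degree at most $D$ to $W$. Its source has dimension at least $D^{k+1}/(k+1)!$.

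Multiplication by $\eta$ embeds $W'$ in $W$, because $\tau^kX$ is integral. So $\dim W/\eta W'=\dim W-\dim W'$, and Lemma~\ref{L:filtration} bounds this difference by a sum of terms $h^0(\omega^j)$. There are at most $m(kD+1)^{k-1}$ terms. In each of them $1\leq j\leq(6k+5)D$, and $h^0(\omega^j)\leq2gj$. Therefore
\[
\dim W/\eta W'\leq2m(6k+5)\,g\,D\,(kD+1)^{k-1}.
\]
For a large enough integer $c_1=c_1(k,m)$ and $D=c_1g$, this is less than $D^{k+1}/(k+1)!$. Some nonzero $Q$ then maps into $\eta W'$. Evaluating at $\nabla_kP$ gives the lemma, since $\sigma_0(P)\neq0$.
\end{proof}

\section{A criterion for a polynomial bound}

We keep the assumptions and notation of Section~\ref{S:ode}. We use B\'ezout's inequality in the following form \cite[Proposition 2.3]{HS}. Let $V$ be a closed subset of complex affine space of dimension at most $r$, whose components have total degree $\Delta$. Then the intersection of $V$ with any collection of hypersurfaces of degree at most $E$ has at most $\Delta E^r$ irreducible components.

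\begin{proposition}\label{P:count}
Suppose that a nonzero $\eta\in H^0(X,\Omega^\tau_{k,m})$ satisfies $\eta(\nabla_kP)=0$ for all $P\in X(K)$. Then
\[
|X(K)|\leq c_2\,g^{4k+3}(q+s)^{2k},
\]
where $c_2$ depends only on $k$ and $m$.
\end{proposition}

\begin{proof}
\emph{Step 1: removing singular solutions.}
Let $Q_0$ be the polynomial of Lemma~\ref{L:elimination}. If $Q_i\notin K$, let $Q_{i+1}$ be its partial derivative with respect to the highest variable occurring in it. After at most $D$ steps we reach a nonzero element of $K$. So for each regular $P$ there is an $i$ such that $Q_i$ vanishes at $(y(P),\delta y(P),\dots)$ and $Q_{i+1}$ does not. Thus the regular points are covered by at most $D$ sets, one for each $i$.

Fix $i$, let $\Sigma$ be the corresponding set, and assume that it is nonempty. Write $Q=Q_i$, let $Y_r$ be its highest variable, and put
\[
\Theta=Q_{Y_r}(Y_0,\dots,Y_r)\,\Psi_Z(Y_0,Z).
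\]
Then $r\leq k$. For $P\in\Sigma$, the tuple
\[
\gamma(P)=\bigl(y(P),\delta y(P),\dots,\delta^ry(P),z(P)\bigr)\in K^{r+2}
\]
satisfies $Q=\Psi=0$ and $\Theta\neq0$.

\emph{Step 2: initial conditions.}
The set $\Sigma$ is finite by Lemma~\ref{L:basic}. So we can choose $b\in B$ such that:
\begin{itemize}
\item $u=t-t(b)$ is a local parameter at $b$;
\item the coefficients of $Q$ are regular at $b$, and the chosen section of $\mathcal N$ generates $\mathcal N$ at $b$;
\item for all $P\in\Sigma$, the tuple $\gamma(P)$ is regular at $b$ and $\Theta(\gamma(P))$ is a unit at $b$.
\end{itemize}
Let $R=\OO_{B,b}[Y_0,\dots,Y_r,Z]$. For $G\in R$, write $\overline G$ for the complex polynomial obtained by evaluating the coefficients at $b$. Put
\[
U=\{c\in\CC^{r+2}:\overline Q(c)=\overline\Psi(c)=0,\ \overline\Theta(c)\neq0\}.
\]
By the Jacobian criterion, $U$ is smooth of dimension $r$. Its closure has total degree at most $dD$.

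There is a unique derivation $\partial$ of $R[1/\Theta]$ which extends $\delta$ and satisfies
\[
\partial Y_j=Y_{j+1}\ \ (j<r),\qquad \partial Q=\partial\Psi=0 .
\]
Solving the last two equations for $\partial Y_r$ and $\partial Z$ shows that $\Theta\partial$ preserves $R$ and raises degrees by at most $e=D+d$. For $G\in R$ we have
\[
\partial\Bigl(\frac{G}{\Theta^{2j}}\Bigr)=\frac{\Theta\cdot(\Theta\partial G)-2jG\cdot(\Theta\partial\Theta)}{\Theta^{2j+2}} .
\]
By induction, $\Theta^{2j}\partial^jY_0$ and $\Theta^{2j}\partial^jZ$ are elements of $R$ of degree at most $2je+1$.

For $c=(c_0,\dots,c_r,c_*)\in U$, consider the Taylor homomorphism
\[
R[1/\Theta]\longrightarrow\CC[[u]],\qquad G\longmapsto\sum_{j\geq0}\overline{\partial^jG}(c)\,\frac{u^j}{j!}.
\]
Let $y_c$ and $z_c$ be the images of $Y_0$ and $Z$. Then
\begin{equation}\label{E:series}
\Psi(y_c,z_c)=0,\qquad y_c^{(j)}(0)=c_j\ \ (j\leq r),\qquad z_c(0)=c_* .
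\end{equation}
For any $M\geq1$, the coefficients of $u^j$ with $j<M$ in $\overline\Theta(c)^{2M}y_c$ and $\overline\Theta(c)^{2M}z_c$ are polynomials in $c$ of degree at most $2Me+1$.

For $P\in\Sigma$, let $c(P)\in U$ be the value of $\gamma(P)$ at $b$. Differentiating $Q(\gamma(P))=\Psi(\gamma(P))=0$ shows that evaluation at $\gamma(P)$ carries $\partial$ to $\delta$. So $y_{c(P)}$ and $z_{c(P)}$ are the expansions of $y(P)$ and $z(P)$ at $b$. In particular, $P\mapsto c(P)$ is injective on $\Sigma$.

\emph{Step 3: equations for rationality.}
Put
\[
n=36g(q+s),\qquad M=(d+11)n+k .
\]
Fix a line bundle $\mathcal M$ of degree $n$ on $B$, with a generator at $b$. Let $T$ be the set of $c\in U$ for which there is a nonzero triple $(v_0,v_1,v_2)\in H^0(B,\mathcal M)^3$ with
\begin{equation}\label{E:pade}
v_0y_c\equiv v_1,\qquad v_0z_c\equiv v_2\pmod{u^M}.
\end{equation}
This is a linear system in at most $3(n+1)$ unknowns. After multiplication by $\overline\Theta(c)^{2M}$, its entries are polynomials in $c$ of degree at most $2Me+1$. So $T$ is cut out in $U$ by minors, of degree at most
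\[
E=3(n+1)(2Me+1).
\]

We claim that $c(P)\in T$ for $P\in\Sigma$. By Lemma~\ref{L:basic}, the bundle $\mathcal M\otimes P^*K_S^{-5}$ has degree at least $g(q+s)\geq q$. It therefore has a nonzero section $v$. The triple $v_i=v\cdot P^*\sigma_i$ is nonzero and satisfies \eqref{E:pade}.

We claim next that $T$ is finite. Let $c\in T$, and choose a triple as in \eqref{E:pade}. If $v_0=0$, then $v_1$ and $v_2$ vanish to order $M>n$ at $b$, so they are zero too. Hence $v_0\neq0$, and $v_0$ vanishes to order at most $n$ at $b$. The functions $\tilde y=v_1/v_0$ and $\tilde z=v_2/v_0$ in $K$ then satisfy
\begin{equation}\label{E:approx}
\tilde y\equiv y_c,\qquad\tilde z\equiv z_c\pmod{u^{M-n}},\qquad M-n>k .
\end{equation}
By \eqref{E:series} and \eqref{E:pade},
\[
\Psi^{\mathrm h}(v_0,v_1,v_2)\equiv v_0^d\,\Psi(y_c,z_c)=0\pmod{u^M}.
\]
The left side is a global section of $\mathcal N\otimes\mathcal M^d$. By \eqref{E:bidegree}, that bundle has degree at most $(d+10)n<M$. So the section is zero, and $\Psi(\tilde y,\tilde z)=0$. Also $\Psi_Z(\tilde y,\tilde z)$ is nonzero at $b$, by \eqref{E:approx} and the definition of $U$. Therefore $(\tilde y,\tilde z)$ comes from a regular point of $X(K)$. By \eqref{E:series} and \eqref{E:approx}, this point determines $c$. As $X(K)$ is finite, so is $T$.

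\emph{Step 4: counting.}
Intersect the closure of $U$ with the zero sets of the minors. The set $T$ is finite and open in this intersection, so each of its points is an irreducible component. B\'ezout's inequality gives
\[
|\Sigma|\leq|T|\leq dD\,E^r\leq dD\,E^k .
\]
Summing over $i$ and adding the points that are not regular, we obtain
\[
|X(K)|\leq d^2+dD^2E^k .
\]
With implied constants depending only on $k$ and $m$, the numbers $d$, $D$ and $e$ are $O(g)$, and $M=O(g^2(q+s))$. So $E=O(g^4(q+s)^2)$, and the proposition follows.
\end{proof}

\section{Global forms vanishing at all rational points}

\subsection{Jet differentials of bounded order and weight}
We need the theorem of Green and Griffiths in a form that is uniform in the surface. We repeat their computation in order to exhibit the uniformity. It relies on Bogomolov's vanishing theorem \cite{Bog79}, \cite[Section 14]{Demailly}: if $S$ is a minimal surface of general type, then
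\begin{equation}\label{E:bogomolov}
H^0\bigl(S,\Sym^aT_S\otimes K_S^{c}\bigr)=0\qquad\text{whenever }a\geq0\text{ and }a>2c .
\end{equation}
Put $H_k=\sum_{i=1}^k1/i$ and $H_k^{(2)}=\sum_{i=1}^k1/i^2$.

\begin{proposition}\label{P:GG}
Let $k\geq1$ and $\rho>0$ satisfy $H_k^2>(2\rho-1)H_k^{(2)}$. There is an integer $m=m(k,\rho)$ such that
\[
H^0\bigl(S,E_{k,m}(S)\otimes K_S^{-1}\bigr)\neq0
\]
for every minimal surface $S$ of general type with $c_2(S)\leq\rho K_S^2$.
\end{proposition}

\begin{proof}
Write $\mathcal E=E_{k,m}(S)\otimes K_S^{-1}$, and assume $m>4k$. We first show that $H^2(S,\mathcal E)=0$. By \eqref{E:GG} and Serre duality, it suffices to show that the bundles
\[
\Sym^{\ell_1}T_S\otimes\dots\otimes\Sym^{\ell_k}T_S\otimes K_S^2,\qquad\textstyle\sum i\ell_i=m,
\]
have no nonzero sections. By the Clebsch-Gordan rule, such a bundle is a direct sum of bundles $\Sym^aT_S\otimes K_S^{2-j}$ with $a+2j=\sum\ell_i\geq m/k>4$. So \eqref{E:bogomolov} applies. It follows that $h^0(S,\mathcal E)\geq\chi(S,\mathcal E)$.

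Let $\alpha,\beta$ be the Chern roots of $\Omega^1_S$. By \eqref{E:GG}, the Chern roots of $\mathcal E$ are indexed by the tuples of nonnegative integers $(a_1,a_1',\dots,a_k,a_k')$ with $\sum i(a_i+a_i')=m$. The root attached to such a tuple is
\[
\xi=(A-1)\alpha+(A'-1)\beta,\qquad A=\sum a_i,\quad A'=\sum a_i' .
\]
Let $N_m$ be the number of tuples. Riemann-Roch gives
\[
\chi(S,\mathcal E)=\sum_\xi\Bigl(\frac{\xi(\xi-K_S)}2+\frac{K_S^2+c_2(S)}{12}\Bigr).
\]
The set of tuples is symmetric under exchanging primed and unprimed entries. Using $\alpha^2+\beta^2=K_S^2-2c_2(S)$ and $\alpha\beta=c_2(S)$, we find
\[
\chi(S,\mathcal E)=\lambda_mK_S^2-\mu_mc_2(S),
\]
where $\lambda_m$ and $\mu_m$ \emph{do not depend on $S$}, and
\[
\lambda_m=\tfrac12\sum A^2+O_k(mN_m),\qquad \mu_m=\sum(A^2-AA')+O_k(mN_m).
\]

As $m\to\infty$, the points $(ia_i/m,\,ia_i'/m)_{i\leq k}$ become equidistributed in the standard simplex with $2k$ barycentric coordinates. On this simplex the square of a coordinate has mean $2/(2k(2k+1))$, and the product of two different coordinates has mean $1/(2k(2k+1))$. Hence
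\[
\frac{\sum A^2}{m^2N_m}\longrightarrow\frac{H_k^2+H_k^{(2)}}{2k(2k+1)},\qquad
\frac{\sum AA'}{m^2N_m}\longrightarrow\frac{H_k^2}{2k(2k+1)} .
\]
So $\mu_m>0$ for large $m$, and
\[
\frac{\lambda_m-\rho\mu_m}{m^2N_m}\longrightarrow\frac{H_k^2-(2\rho-1)H_k^{(2)}}{4k(2k+1)}>0 .
\]
Fix $m>4k$ with $\mu_m>0$ and $\lambda_m>\rho\mu_m$. For every $S$ as in the statement, we then have $\chi(S,\mathcal E)\geq(\lambda_m-\rho\mu_m)K_S^2>0$.
\end{proof}

We use the proposition for two pairs $(k,\rho)$. For $(25,5)$ the hypothesis holds because
\[
H_{25}^2>14.56>14.46>9H_{25}^{(2)} .
\]
For $(5,25/11)$ it holds because
\[
H_5^2>5.21>5.19>\tfrac{39}{11}H_5^{(2)} .
\]
Note that $(2g+1)/(g-1)$ is at most $5$ for $g\geq2$, and at most $25/11$ for $g\geq12$. Let $m$ be the larger of the two integers $m(25,5)$ and $m(5,25/11)$.

\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Theorems~\ref{T:equation} and~\ref{T:main}]
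We may assume that $X(K)$ is nonempty. Put $k=k(g)$, and take $C\geq40m$.

Suppose first that $q\geq1$. The hypothesis implies $s\geq1$, so $K_f^2\geq s/5>0$ by \eqref{E:euler}. By Lemma~\ref{L:basic}(3), Proposition~\ref{P:GG} applies to $S$ with one of the two pairs above. It gives a nonzero section of $E_{k,m'}(S)\otimes K_S^{-1}$ for some $m'\leq m$. By Lemma~\ref{L:basic}(1), every $P\in X(K)$ satisfies
\[
K_S\cdot P\geq K_f\cdot P\geq\frac{s}{20g^2}>m(2q-2).
\]
Lemma~\ref{L:restriction} now gives a nonzero $\eta\in H^0(X,\Omega^\tau_{k,m})$ which vanishes at $\nabla_kP$ for all $P\in X(K)$. This is Theorem~\ref{T:equation}.

By Proposition~\ref{P:count}, $|X(K)|$ is at most an absolute constant times $g^{4k+3}(q+s)^{2k}$. If $g\geq12$, then $4k+3=23$. If $g\leq11$, the power of $g$ is bounded. After enlarging $C$, we obtain Theorem~\ref{T:main}.

Now suppose that $q=0$. Let $B'\to B$ be a double cover branched at four points over which $f$ is smooth, and put $K'=\CC(B')$. Then $B'$ has genus one, and $X_{K'}$ has $2s$ places of bad reduction. Since $X(K)\subset X(K')$ and $1+2s\leq3s$, Theorem~\ref{T:main} follows from the case $q=1$, with a larger $C$. That case also gives a nonzero form in $H^0(X,\Omega^\tau_{k,m})\otimes_KK'$ which vanishes at $\nabla_kP$ for all $P\in X(K)$. Its components in a $K$-basis of $K'$ have the same vanishing property, and one of them is nonzero. This proves Theorem~\ref{T:equation}.
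\end{proof}

\subsection{Applications to curves}
\begin{proof}[Proof of Corollary~\ref{C:main}]
A smooth family of curves of genus at least two over $\PP^1$ is constant. So in (1) we have $s\geq1$, and Theorem~\ref{T:main} applies. In (2) we have $K_f^2>0$. If $s>Cg^2\max\{q-1,0\}$, apply Theorem~\ref{T:main}. Otherwise $s$ is bounded in terms of $g$ and $q$, and so is $|X(K)|$, by Lemma~\ref{L:basic}(2).
\end{proof}

The theorem of de Franchis says that there are finitely many nonconstant maps from a given curve to a given curve of genus at least two. The general bounds for their number are at least exponential in the genus of the source; see \cite{Kani,Tanabe}. For hyperelliptic sources we get a polynomial bound.

\begin{cor}\label{C:deFranchis}
There is an absolute constant $C'$ with the following property. If $Y'$ is a complex hyperelliptic curve of genus $\gamma$, and $Y$ is a complex curve of genus $g\geq2$, then there are at most $C'\gamma^{50}$ nonconstant morphisms $Y'\to Y$.
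\end{cor}

\begin{proof}
Write $Y'$ as $w^2=G(t)$, with hyperelliptic involution $\iota$. Let $\varphi\colon Y'\to Y$ be nonconstant. Since $\iota$ acts by $-1$ on holomorphic differentials, the pullback of a ratio of holomorphic differentials on $Y$ lies in $\CC(t)$. Such ratios cannot generate $\CC(Y)$, because $Y$ is not rational. So $Y$ is hyperelliptic, say $v^2=G_0(x)$.

The function $x$ is a ratio of holomorphic differentials, so $\varphi^*x\in\CC(t)$. The form $\varphi^*(dx/v)$ is anti-invariant under $\iota$, so $\varphi^*v=wv_1$ with $v_1\in\CC(t)$. Thus $\varphi$ determines, and is determined by, a $\CC(t)$-point of the quadratic twist
\[
X\colon\quad G(t)\,v_1^2=G_0(x).
\]
This curve has good reduction away from the $2\gamma+2$ branch points of $Y'\to\PP^1$. It has bad reduction at those points, since inertia acts there by $-1$ on its first cohomology. By Theorem~\ref{T:main}, there are at most $Cg^{23}(2\gamma+2)^{2k(g)}$ maps. As $g\leq\gamma$, this is $O(\gamma^{33})$ if $g\geq12$ and $O(\gamma^{50})$ if $g\leq11$.
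\end{proof}

\begin{thebibliography}{BHPV04}

\bibitem[BHPV04]{BHPV} W. Barth, K. Hulek, C. Peters and A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem[Bea82]{Beauville} A. Beauville, \emph{L'in\'egalit\'e $p_g\geq2q-4$ pour les surfaces de type g\'en\'eral}, Bull. Soc. Math. France 110 (1982), 343--346.

\bibitem[Bin17]{Binyamini} G. Binyamini, \emph{Bezout-type theorems for differential fields}, Compos. Math. 153 (2017).

\bibitem[BCN22]{BCN} G. Binyamini, R. Cluckers and D. Novikov, \emph{Point counting and Wilkie's conjecture for non-Archimedean Pfaffian and Noetherian functions}, Duke Math. J. 171 (2022).

\bibitem[Bog77]{Bog77} F. Bogomolov, \emph{Families of curves on a surface of general type}, Dokl. Akad. Nauk SSSR 236 (1977).

\bibitem[Bog79]{Bog79} F. Bogomolov, \emph{Holomorphic tensors and vector bundles on projective varieties}, Math. USSR Izv. 13 (1979).

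\bibitem[Bom73]{Bombieri} E. Bombieri, \emph{Canonical models of surfaces of general type}, Publ. Math. IH\'ES 42 (1973).

\bibitem[Bui93]{Buium93} A. Buium, \emph{Effective bound for the geometric Lang conjecture}, Duke Math. J. 71 (1993).

\bibitem[Bui94]{Buium94} A. Buium, \emph{Differential algebra and Diophantine geometry}, Hermann, 1994.

\bibitem[Cap02]{Caporaso} L. Caporaso, \emph{On certain uniformity properties of curves over function fields}, Compositio Math. 130 (2002).

\bibitem[CHM97]{CHM} L. Caporaso, J. Harris and B. Mazur, \emph{Uniformity of rational points}, J. Amer. Math. Soc. 10 (1997).

\bibitem[Dem97]{Demailly} J.-P. Demailly, \emph{Algebraic criteria for Kobayashi hyperbolic projective varieties and jet differentials}, Proc. Sympos. Pure Math. 62, Part 2 (1997).

\bibitem[DGH21]{DGH} V. Dimitrov, Z. Gao and P. Habegger, \emph{Uniformity in Mordell-Lang for curves}, Ann. of Math. 194 (2021).

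\bibitem[DF23]{DF} T. Dupuy and J. Freitag, \emph{Order one differential equations on nonisotrivial algebraic curves}, arXiv preprint, 2023.

\bibitem[Gra65]{Grauert} H. Grauert, \emph{Mordells Vermutung \"uber rationale Punkte auf algebraischen Kurven und Funktionenk\"orper}, Publ. Math. IH\'ES 25 (1965).

\bibitem[GG80]{GG} M. Green and P. Griffiths, \emph{Two applications of algebraic geometry to entire holomorphic mappings}, The Chern Symposium 1979, Springer, 1980.

\bibitem[HLY26]{HLY} Z. Han, W. Luo and J. Yu, \emph{Uniform Mordell-Lang conjecture for semiabelian varieties}, arXiv:2609.17233.

\bibitem[Hei04]{Heier} G. Heier, \emph{Uniformly effective Shafarevich conjecture on families of hyperbolic curves over a curve with prescribed degeneracy locus}, J. Math. Pures Appl. 83 (2004).

\bibitem[HS80]{HS} J. Heintz and C.-P. Schnorr, \emph{Testing polynomials which are easy to compute}, Proc. 12th ACM Symposium on Theory of Computing, 1980.

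\bibitem[HP00]{HP} E. Hrushovski and A. Pillay, \emph{Effective bounds for the number of transcendental points on subvarieties of semi-abelian varieties}, Amer. J. Math. 122 (2000).

\bibitem[Kan86]{Kani} E. Kani, \emph{Bounds on the number of non-rational subfields of a function field}, Invent. Math. 85 (1986).

\bibitem[K\"uh21]{Kuhne} L. K\"uhne, \emph{Equidistribution in families of abelian varieties and uniformity}, arXiv:2101.10272.

\bibitem[LY26]{LY} N. Looper and J. W. Yap, \emph{Uniform boundedness of small points on abelian varieties over function fields}, arXiv:2603.23396.

\bibitem[Man63]{Manin} Yu. Manin, \emph{Rational points on algebraic curves over function fields}, Izv. Akad. Nauk SSSR Ser. Mat. 27 (1963).

\bibitem[MD84]{MD} M. Martin-Deschamps, \emph{Propri\'et\'es de descente des vari\'et\'es \`a fibr\'e cotangent ample}, Ann. Inst. Fourier 34 (1984).

\bibitem[Nog81]{Noguchi} J. Noguchi, \emph{A higher dimensional analogue of Mordell's conjecture over function fields}, Math. Ann. 258 (1981).

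\bibitem[Pre26]{Serre} \emph{On Serre's uniformity question and the Bombieri-Lang conjecture}, preprint, arXiv:2612.13015.

\bibitem[Ros07]{Rosen} E. Rosen, \emph{Order 1 strongly minimal sets in differentially closed fields}, arXiv:math/0510233.

\bibitem[Tan95]{Tan} S.-L. Tan, \emph{Height inequality of algebraic points on curves over functional fields}, J. Reine Angew. Math. 461 (1995).

\bibitem[Tnb99]{Tanabe} M. Tanabe, \emph{A bound for the theorem of de Franchis}, Proc. Amer. Math. Soc. 127 (1999).

\bibitem[Xia87]{Xiao} G. Xiao, \emph{Fibered algebraic surfaces with low slope}, Math. Ann. 276 (1987).

\bibitem[Yu23]{Yu} J. Yu, \emph{An explicit uniform Mordell conjecture over function fields of characteristic zero}, arXiv preprint, 2023.

\end{thebibliography}

\end{document}
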